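\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{modelthm}{Model Theorem}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\overline X}
\newcommand{\dbar}{\bar\partial}
\newcommand{\euc}{\omega_{\mathrm{euc}}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Chern numbers of quotients of bounded domains}
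\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact quotient of an arbitrary bounded domain in $\C^2$ satisfies $c_1^2\ge 2c_2$. In particular, a compact complex surface uniformized by a bounded domain has nonnegative signature. The inequality is sharp and goes in the direction opposite to that of Bogomolov--Miyaoka--Yau. It holds for singular quotients, and for quasi-projective ones under a hypothesis on the monodromy at infinity. We also relate the ratio $c_1^2/c_2$ to the weighted Bergman spaces of the domain, which yields a characterization of the ball.
\end{abstract}
\maketitle

\section{Introduction}

Consider a bounded domain $\Omega\subset\C^n$, a discrete group $\Gamma\subset\Aut(\Omega)$, and the quotient $X=\Gamma\backslash\Omega$. In dimension one, the compact curves obtained from free actions are exactly those of general type. In higher dimension, one would like to know which varieties arise in this way.

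Boucksom and Diverio \cite{BD} showed that all subvarieties of a compact \'etale quotient are of general type. Cadorel, Diverio and Guenancia \cite{CDG} extended this to singular and noncompact quotients, where the canonical class must be corrected by a covering divisor. These theorems hold for all manifolds \emph{of bounded type}, i.e.\ carrying a bounded strictly plurisubharmonic function. They therefore do not distinguish a domain from a submanifold of a polydisc. Recent preprints even derive the conclusion of \cite{BD} from Kobayashi hyperbolicity alone \cite{OAI,QT}, and prove the converse for surfaces \cite{GHX}. To see what is specific to domains one needs finer invariants, and the first to consider are the Chern numbers.

\begin{question}\label{q}
What is the range of the ratio $c_1^2/c_2$ for compact quotients of bounded domains in $\C^2$?
\end{question}

The ratio is $3$ for quotients of the ball and $2$ for quotients of the bidisc \cite{Hir58}. Kodaira fibrations \cite{Kod,At69} are covered by bounded domains \cite{Bers,Gri}, and their ratios lie strictly between $2$ and $3$. The upper bound $3$ holds for every surface of general type \cite{Miy,Yau}. On the other hand, the ratios of minimal surfaces of general type are dense in $[\frac15,3]$ by \cite{Som}. We find the optimal lower bound.

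\begin{modelthm}
Let $X$ be a compact complex surface having a Galois \'etale cover which is a bounded domain in $\C^2$. Then
$$c_1^2(X)\ge 2c_2(X).$$
Equivalently, $K_X^2\ge 8\chi(\mathcal O_X)$, or again, the signature $\tau(X)$ is nonnegative.
\end{modelthm}

Nothing is assumed about the boundary of $\Omega$, its topology, the curvature of its invariant metrics, or the structure of $\Gamma$. It is essential, however, that $\Omega$ be open in $\C^2$.

\begin{ex}\label{ex:hyp}
Let $Y$ be a product of three curves of genus at least two, and let $S\subset Y$ be a smooth ample divisor. By the Lefschetz theorem, the universal cover of $S$ is a closed submanifold of the tridisc, so it is Stein and of bounded type. Since $\mathrm{ch}_2(T_Y)=0$, the normal bundle sequence gives $c_1^2(S)-2c_2(S)=-S^3<0$. Hence no Galois \'etale cover of $S$ is a bounded domain.
\end{ex}

\subsection{Main results}
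Discrete subgroups of $\Aut(\Omega)$ act properly discontinuously. They are allowed to have torsion throughout.

\medskip\noindent
$\bullet$ \textsc{Compact singular quotients}

\noindent
Let $X=\Gamma\backslash\Omega$ be compact of dimension two. Let $\Delta_X=\sum(1-\frac1{m_i})D_i$ be its covering divisor in the sense of \cite{CDG}, so that $m_i$ is the branching order of $\Omega\to X$ along $D_i$. The Chern numbers of the quotient orbifold are
$$c_1^2=(K_X+\Delta_X)^2,\qquad c_2=e_{\rm orb}(X).$$
They are the integrals, over a fundamental domain, of the Chern forms of any invariant K\"ahler metric on $\Omega$. We set $\chi=\frac1{12}(c_1^2+c_2)$.

\begin{bigthm}\label{A}
Let $\Omega\subset\C^2$ be a bounded domain and let $\Gamma\subset\Aut(\Omega)$ be a discrete subgroup with compact quotient $X$. Then
$$(K_X+\Delta_X)^2\ge 2\,e_{\rm orb}(X).$$
\end{bigthm}

Together with the orbifold Bogomolov--Miyaoka--Yau inequality, this gives $2\le c_1^2/c_2\le3$, and both ends are attained.

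\medskip\noindent
$\bullet$ \textsc{Quasi-projective quotients}

\noindent
Let $\X$ be a smooth projective surface, let $D=\sum D_i$ be a simple normal crossing divisor, and let $D_\infty$ be a union of components of $D$. Suppose that $\X\setminus D_\infty=\Gamma\backslash\Omega$, and that the quotient map is \'etale over $\X\setminus D$. We put $m_i=\infty$ if $D_i\subset D_\infty$. Otherwise $m_i$ denotes the branching order along $D_i$. Set $\Delta=\sum(1-\frac1{m_i})D_i$.

\begin{bigthm}\label{B}
In this setting, assume that $\Omega\subset\C^2$ is a bounded domain. Assume also that, at each point lying on exactly $k\ge1$ components of $D_\infty$, the local meridians of these components generate a subgroup of $\Gamma$ isomorphic to $\Z^k$. Then $(K_{\X}+\Delta)^2\ge2\,e_{\rm orb}(\X,\Delta)$. Equivalently,
$$3\,\tau(\X)\ \ge\ \sum_i\Big(1-\frac1{m_i^2}\Big)D_i^2 .$$
\end{bigthm}

\medskip\noindent
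$\bullet$ \textsc{The Chern ratio and the function theory of the domain}

\noindent
Let $K_\Omega(z)$ be the Bergman kernel of $\Omega$ on the diagonal. We write $\omega_B$ for the Bergman metric, $\euc$ for the Euclidean metric and $d\lambda$ for Lebesgue measure. For $t\in\mathbb R$, set
$$\cA_t(\Omega)=\Big\{f\in\mathcal O(\Omega)\ :\ \int_\Omega|f|^2K_\Omega^{1-t}\,d\lambda<\infty\Big\}.$$
These spaces increase with $t$, because $K_\Omega$ has a positive lower bound.

\begin{bigthm}\label{C}
In the setting of Theorem~\ref{A}, assume that $\Omega$ is simply connected.
\begin{enumerate}
\item If $t\ge\frac12$ and $\cA_t(\Omega)=0$, then $t(1-t)\,c_1^2\ge2\chi$.
\item The space $\cA_t(\Omega)$ is zero for $t\le\frac12$ and nonzero for $t>\frac23$. It is zero for $t=\frac23$ if and only if $\Omega$ is biholomorphic to the ball.
\item If $\euc\le C\,K_\Omega^{-\theta}\,\omega_B$ for some constants $C>0$ and $\theta\ge0$, then
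$$(1-\theta^2)\,c_1^2\ge8\chi .$$
In particular $c_1^2>2c_2$ as soon as $\theta>0$.
\end{enumerate}
\end{bigthm}

Equality holds in (3) for the bidisc, with $\theta=0$, and for the ball, with $\theta=\frac13$.

\medskip\noindent
$\bullet$ \textsc{A vanishing theorem in any dimension}

\noindent
The embedding of $\Omega$ in affine space enters through the following statement.

\begin{bigthm}\label{D}
Let $\Omega\subset\C^n$ be a bounded domain, and let $\omega$ be a complete Hermitian metric on $\Omega$ with $\omega\ge c\,\euc$ for some $c>0$. Then a holomorphic $n$-form $\sigma$ on $\Omega$ satisfying $\int_\Omega|\sigma|_\omega\,dV_\omega<\infty$ is zero.
\end{bigthm}

Two natural problems are not solved here. We do not know whether equality in Theorem~\ref{A} forces the universal cover of $\Omega$ to be the bidisc. Nor do we know whether the inequality $(c_1^2-2c_2)\cdot K_X^{n-2}\ge0$ holds in dimension $n\ge3$; see Remark~\ref{rem:higher}.

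\subsection{Relation to earlier results}
\mbox{}

$\bullet$ Zheng \cite{Zhe} obtained $c_1^2\ge2c_2$ for compact K\"ahler surfaces of nonpositive Riemannian sectional curvature, from a pointwise inequality for the Pontryagin form. For Kodaira fibrations, the inequality comes from the positivity of the relative canonical bundle. As pointed out in \cite{CDG}, curvature hypotheses are not available on a general bounded domain, and there need be no fibration either. To our knowledge, the inequality was not previously known for general bounded domains, even for free actions.

$\bullet$ The index theorem on coverings is due to Atiyah \cite{At76}, and its use in finite volume to Cheeger and Gromov \cite{ChG}. Producing holomorphic sections on a covering in this way, including for real powers of a line bundle, is an idea of Gromov \cite{Gro}; see also \cite{Kol}. The interpretation of the cohomology of $K^{1/2}$ as harmonic spinors is due to Hitchin \cite{Hit}, and the cutoff argument in Section~\ref{s:van} to Gaffney \cite{Gaf}. Our contribution is to observe that boundedness of the domain kills the $L^2$ holomorphic half-forms, and that this determines the sign of the signature.

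\subsection{Outline of the proof}
Suppose that $\Omega$ is simply connected. The $L^2$ index of the Dolbeault complex of $K_\Omega^{1/2}$, the square root of the canonical bundle, is
$$h^0-h^1+h^2=\frac{2c_2-c_1^2}{24},$$
and Serre duality exchanges the terms of degrees $0$ and $2$. If $c_1^2<2c_2$, there is thus a nonzero $L^2$ holomorphic half-form. Its square is a holomorphic $2$-form which is $L^1$ for the invariant metric.

Extend this form by zero to $\C^2$. The invariant metric is complete and dominates the Euclidean one, so no boundary term appears when we apply $\dbar$. The extension is then holomorphic with compact support, which is absurd.

If $\Omega$ is not simply connected, $\Gamma$ need not preserve the chosen square root. We then work on a covering of $\Omega$ whose deck group has exponent two, and return to $\Omega$ by Fourier analysis on this group.

\subsection{Organization of the paper}
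\mbox{}

$\bullet$ \S\ref{s:van}. Proof of Theorem~\ref{D}, and vanishing of half-forms.

$\bullet$ \S\ref{s:index}. The index formula, in a form allowing torsion, cusps and real powers.

$\bullet$ \S\ref{s:main}. Proofs of Theorems~\ref{A}, \ref{B} and \ref{C}, followed by examples.

\section{A vanishing theorem on bounded domains}\label{s:van}

Let $\Omega\subset\C^n$ be a bounded domain with a Hermitian metric $\omega=\frac i2\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$. We write
$$dz=dz_1\wedge\dots\wedge dz_n,\qquad V=\det(g_{j\bar k}),\qquad \rho=\max_j|dz_j|_\omega .$$
Norms are normalized so that $|dz_j|_{\euc}=1$. Thus $dV_\omega=V\,d\lambda$, and Hadamard's inequality gives
\begin{equation}\label{had}
V^{-1/2}=|dz|_\omega\le\rho^n .
\end{equation}
\emph{In this section, $\omega$ is complete and $\rho$ is bounded.} The second condition is equivalent to $\omega\ge c\,\euc$ for some $c>0$.

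\subsection{Integrable canonical forms}
For $\sigma=g\,dz$ we have $|\sigma|_\omega\,dV_\omega=|g|V^{1/2}d\lambda$. Since $\rho$ is bounded, Theorem~\ref{D} follows from the next statement.

\begin{prop}\label{p:L1}
Let $g\in\mathcal O(\Omega)$ satisfy $\int_\Omega|g|\,\rho^{n-1}V^{1/2}\,d\lambda<\infty$. Then $g=0$.
\end{prop}

\begin{proof}
By \eqref{had} we have $\rho^{n-1}V^{1/2}\ge1/\sup\rho$. Hence $g\in L^1(\Omega,d\lambda)$. Let $\tilde g\in L^1(\C^n)$ be its extension by zero.

As $\omega$ is complete, there are smooth functions $\eta_k:\Omega\to[0,1]$ with compact support and $|d\eta_k|_\omega\le1$, such that $\eta_k=1$ on any given compact set for $k$ large. Fix $u\in C_c^\infty(\C^n)$ and an index $j$, and put
$$\psi=u\,d\bar z_1\wedge\dots\wedge\widehat{d\bar z_j}\wedge\dots\wedge d\bar z_n .$$
The form $\eta_k\,g\,dz\wedge\psi$ has compact support in $\Omega$, and $g\,dz$ is closed. Stokes' formula gives
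\begin{equation}\label{stokes}
\int_\Omega d\eta_k\wedge g\,dz\wedge\psi+(-1)^n\int_\Omega\eta_k\,g\,dz\wedge\dbar\psi=0 .
\end{equation}
Since $|\psi|_\omega\le\sup|u|\,\rho^{n-1}$, the first integral is bounded in absolute value by a constant times
$$\int_{\mathrm{supp}(d\eta_k)}|g|\,\rho^{n-1}V^{1/2}\,d\lambda ,$$
which tends to zero. Dominated convergence applies to the second integral, because $g\in L^1(\Omega,d\lambda)$. In the limit, \eqref{stokes} becomes
$$\int_{\C^n}\tilde g\,\frac{\partial u}{\partial\bar z_j}\,d\lambda=0 .$$
Thus $\dbar\tilde g=0$ on $\C^n$ in the sense of distributions, and $\tilde g$ agrees almost everywhere with an entire function. This function vanishes outside a bounded set, so it is zero.
\end{proof}

\subsection{Half-forms}\label{ss:half}
Let $A=H_1(\Omega,\Z/2\Z)$. This is a countable abelian group in which every element is its own inverse. Let
$$q:\Omega_2\longrightarrow\Omega$$
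be the connected Galois cover with group $A$. We keep the letters $\omega$, $V$ and $d\lambda$ for the pull-backs of these objects to any cover of $\Omega$.

\begin{lem}\label{l:cover}
Every automorphism of $\Omega$ lifts to $\Omega_2$. If $h\in\mathcal O(\Omega)$ has no zeros, then $h\circ q$ has a holomorphic square root.
\end{lem}

\begin{proof}
The group $\pi_1(\Omega_2)$ is the intersection of the kernels of all homomorphisms $\pi_1(\Omega)\to\Z/2\Z$. It is a characteristic subgroup, which gives the first claim. The winding number of $h$ modulo $2$ is one of these homomorphisms, which gives the second.
\end{proof}

\begin{prop}\label{p:half}
Let $f\in\mathcal O(\Omega_2)$ satisfy $\int_{\Omega_2}|f|^2V^{1/2}\,d\lambda<\infty$. Then $f=0$.
\end{prop}

\begin{proof}
For $a\in A$ and $z\in\Omega$, set
$$g_a(z)=\sum_{x\in q^{-1}(z)}f(x)\,f(a\cdot x).$$
By the Cauchy--Schwarz inequality, the sum of the absolute values of the terms is at most $u(z)=\sum_{x\in q^{-1}(z)}|f(x)|^2$. By hypothesis, $\int_\Omega uV^{1/2}d\lambda<\infty$. Over a small ball of $\Omega$, the series defining $g_a$ is therefore a series of holomorphic functions which converges absolutely in $L^1$. So $g_a$ is holomorphic, and $\int_\Omega|g_a|V^{1/2}d\lambda<\infty$. By Proposition~\ref{p:L1}, $g_a=0$.

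Now choose $x\in\Omega_2$ with $u(q(x))<\infty$; almost every $x$ has this property. Define $c\in\ell^2(A)$ by $c(b)=f(b\cdot x)$. Since $b=-b$ in $A$, we have for every $a\in A$
$$(c*c)(a)=\sum_{b\in A}c(b)\,c(a+b)=g_a(q(x))=0 .$$
The Fourier transform $\hat c$ is an $L^2$ function on the compact dual group of $A$. The identity above says that all Fourier coefficients of the integrable function $\hat c^{\,2}$ vanish. Hence $\hat c=0$ almost everywhere, and $f(x)=c(0)=0$.
\end{proof}

\section{An index formula for real powers of the canonical bundle}\label{s:index}

The result of this section is a variant of the theorems of \cite{At76,ChG}. We give the proof because our group may have torsion and a noncompact quotient, and acts on the line bundle only projectively.

\subsection{The setting}
\begin{defi}\label{d:bg}
A K\"ahler surface $(M,\omega)$ has \emph{bounded geometry} if each $x\in M$ is the image of $0$ under a holomorphic open embedding $\phi_x$ of the unit ball of $\C^2$ into $M$, such that $\phi_x^*\omega\ge c\,\euc$ and the coefficients of $\phi_x^*\omega$ are bounded in every $C^k$ norm. The constant $c>0$ and these bounds must not depend on $x$.
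\end{defi}

Such a metric is complete and has positive injectivity radius, and all covariant derivatives of its curvature are bounded. The property passes to covering spaces.

\begin{assumption}\label{ass}
We are given a connected \'etale cover $M$ of a domain of $\C^2$, a K\"ahler metric $\omega$ of bounded geometry on $M$, and a real number $t$. A group $\Lambda\subset\Aut(M)$ acts properly discontinuously and preserves $\omega$, with a measurable fundamental domain $F$ of finite volume. For every $\gamma\in\Lambda$ there is a holomorphic function $j_\gamma$ on $M$ such that
$$|j_\gamma|=|J_\gamma|^t,\qquad\text{where }\gamma^*dz=J_\gamma\,dz .$$
\end{assumption}

As before we write $dV_\omega=V\,d\lambda$, and for $r\in\mathbb R$ we set
$$\mathcal H_r=\Big\{f\in\mathcal O(M):\int_M|f|^2V^{1-r}d\lambda<\infty\Big\}.$$
Let $c_1^2$ and $c_2$ be the integrals over $F$ of the Chern forms $c_1(\omega)^2$ and $c_2(\omega)$.

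\begin{prop}\label{p:index}
Under Assumption~\ref{ass}, suppose that $\mathcal H_t=\mathcal H_{1-t}=0$. Then
$$P(t):=\frac{c_1^2+c_2}{12}-\frac{t(1-t)}2\,c_1^2\ \le\ 0 .$$
\end{prop}

\subsection{Proof of Proposition~\ref{p:index}}
Let $L$ be the trivial holomorphic line bundle on $M$, with the metric $|1|^2=V^{-t}$. Its Chern form is $-t\,c_1(\omega)$. Since $(V\circ\gamma)\,|J_\gamma|^2=V$, the map $v\mapsto j_\gamma\,\gamma^*v$ on $L$-valued forms is induced by a holomorphic isometry $\gamma^*L\simeq L$. In particular it is unitary and commutes with $\dbar$. We will not need any cocycle relation between the $j_\gamma$.

Consider $\mathsf D=\dbar+\dbar^*$ on $L$-valued $(0,*)$-forms. It is essentially self-adjoint, because $\omega$ is complete. Put $\Box=\mathsf D^2$. Let $k^q_s(x,y)$ be the kernel of $e^{-s\Box}$ in degree $(0,q)$, and set
$$\vartheta_q(s)=\int_F\tr k_s^q(x,x)\,dV_\omega(x),\qquad I(s)=\vartheta_0(s)-\vartheta_1(s)+\vartheta_2(s).$$

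\medskip\noindent
\textbf{Step 1. Small times.}

\noindent
The curvature of $L$ and its covariant derivatives are bounded. In this situation, the heat kernel is bounded for each $s>0$, and its asymptotic expansion on the diagonal as $s\to0$ is uniform on $M$; see \cite[\S2]{Roe}. In particular the $\vartheta_q(s)$ are finite. By the local Riemann--Roch theorem for K\"ahler metrics \cite{Pat}, the form $\sum_q(-1)^q\tr k_s^q(x,x)\,dV_\omega$ converges to the top degree part of $\mathrm{Td}(\omega)\,e^{-tc_1(\omega)}$, which is
$$\frac{c_1(\omega)^2+c_2(\omega)}{12}-\frac t2\,c_1(\omega)^2+\frac{t^2}2\,c_1(\omega)^2 .$$
Since $F$ has finite volume, $I(s)\to P(t)$ as $s\to0$.

\medskip\noindent
\textbf{Step 2. The function $I$ is constant.}

\noindent
Let $b\ge0$ be a measurable function on $M\times M$, invariant under the diagonal action of $\Lambda$. By Tonelli's theorem,
\begin{equation}\label{swap}
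\int_{F\times M}b=\sum_{\gamma\in\Lambda}\int_{F\times\gamma F}b=\sum_{\gamma\in\Lambda}\int_{\gamma^{-1}F\times F}b=\int_{M\times F}b .
\end{equation}
Let $B_s$ be the operator $\mathsf D\,e^{-s\Box/2}$, from forms of even degree to forms of odd degree. The squared pointwise Hilbert--Schmidt norm $b(x,y)=|B_s(x,y)|^2$ of its kernel is $\Lambda$-invariant. The operator $B_sB_s^*$ is $\Box e^{-s\Box}$ in odd degree, and $B_s^*B_s$ is $\Box e^{-s\Box}$ in even degree. Hence
$$\int_Mb(x,y)\,dV_\omega(y)=-\partial_s\tr k_s^1(x,x),\qquad
\int_Mb(x,y)\,dV_\omega(x)=-\partial_s\big(\tr k_s^0+\tr k_s^2\big)(y,y).$$
We insert these identities in \eqref{swap} and integrate over $s\in[s_1,s_2]$, using Tonelli's theorem again. The result is $I(s_1)=I(s_2)$.

\medskip\noindent
\textbf{Step 3. Large times.}

\noindent
Let $\Pi^q$ be the kernel of the orthogonal projection onto the $L^2$ harmonic $(0,q)$-forms. By the spectral theorem, $\tr k_s^q(x,x)$ decreases to $\tr\Pi^q(x,x)$ as $s\to\infty$. By dominated convergence and the first two steps,
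\begin{equation}\label{index}
P(t)=h^0-h^1+h^2,\qquad h^q=\int_F\tr\Pi^q(x,x)\,dV_\omega(x)\ \ge0 .
\end{equation}
An $L^2$ harmonic form is annihilated by $\mathsf D$, hence by both $\dbar$ and $\dbar^*$. In degree $0$, the harmonic space is therefore $\mathcal H_t$. In degree $2$, write $v=w\,d\bar z_1\wedge d\bar z_2$, so that $\|v\|^2=\int_M|w|^2V^{-t}d\lambda$. The equation $\dbar^*v=0$ says that $f=\bar w\,V^{-t}$ is holomorphic, and then $\|v\|^2=\int_M|f|^2V^td\lambda$. So the harmonic space in degree $2$ is anti-isomorphic to $\mathcal H_{1-t}$.

Our hypothesis gives $h^0=h^2=0$, and thus $P(t)=-h^1\le0$. \qed

\section{Applications to quotients of bounded domains}\label{s:main}

\subsection{The main inequality}
Theorems~\ref{A} and \ref{B} are special cases of the following result.

\begin{thm}\label{t:main}
Let $\Omega\subset\C^2$ be a bounded domain and let $\Gamma\subset\Aut(\Omega)$ be discrete. Let $\omega$ be a $\Gamma$-invariant K\"ahler metric of bounded geometry on $\Omega$, for which $\Gamma\backslash\Omega$ has finite volume. Then
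$$\int_{\Gamma\backslash\Omega}\big(c_1(\omega)^2-2c_2(\omega)\big)\ge0 .$$
\end{thm}

\begin{proof}
The functions $z_j\circ\phi_x$ are uniformly bounded on the unit ball. By Cauchy's estimates, so are their differentials at $0$. Hence $\rho$ is bounded. As $\omega$ is complete, the results of Section~\ref{s:van} apply.

Let $M=\Omega_2$, and let $\Lambda$ be the group of all lifts to $M$ of elements of $\Gamma$. By Lemma~\ref{l:cover}, $\Lambda$ is an extension of $\Gamma$ by the deck group $A$. It acts properly discontinuously, and $\Lambda\backslash M=\Gamma\backslash\Omega$. For $\gamma\in\Lambda$, the function $J_\gamma$ is the pull-back of the Jacobian of an automorphism of $\Omega$. By the same lemma, it has a holomorphic square root $j_\gamma$. So Assumption~\ref{ass} holds with $t=\frac12$.

Proposition~\ref{p:half} says that $\mathcal H_{1/2}=0$. Proposition~\ref{p:index} then gives
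$$0\ge P\big(\tfrac12\big)=\frac{c_1^2+c_2}{12}-\frac{c_1^2}8=\frac{2c_2-c_1^2}{24}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The Bergman metric $\omega_B$ is K\"ahler and $\Gamma$-invariant. It has bounded geometry: take Euclidean balls of a fixed small radius centered in a compact set which meets every orbit, and translate them by $\Gamma$. Now apply Theorem~\ref{t:main}.
\end{proof}

The Model Theorem is the case of a free action. Its equivalent forms follow from $3\tau=c_1^2-2c_2$ and $12\chi(\mathcal O_X)=c_1^2+c_2$.

\begin{rem}\label{rem:higher}
The proof gives the exact formula $c_1^2-2c_2=24\,h^1$, where $h^1$ is the von Neumann dimension of the space of $L^2$ harmonic $(0,1)$-forms on $\Omega_2$ with values in the half-canonical bundle. In dimension $n$, Proposition~\ref{p:half} still kills the harmonic spaces of degrees $0$ and $n$. For $n\ge3$, however, the remaining degrees have both parities, and no inequality follows.
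\end{rem}

\subsection{The quasi-projective case}
\begin{proof}[Proof of Theorem~\ref{B}]
We proceed in three steps.

\medskip\noindent
\textbf{Step 1. Local structure of the cover.}

\noindent
Let $U\subset\X$ be a small bidisc with coordinates $(x_1,x_2)$, such that $D\cap U\subset\{x_1x_2=0\}$. Let $m_1,m_2$ be the multiplicities of the two axes, with the value $1$ for an axis not contained in $D$. A connected component of the preimage of $U\setminus\{x_1x_2=0\}$ corresponds to a subgroup $R$ of the fundamental group $\Z^2$. We claim that
\begin{equation}\label{R}
R=m_1\Z\oplus m_2\Z,\qquad\text{where }\infty\cdot\Z=0 .
\end{equation}
The intersections of $R$ with the two axes of $\Z^2$ are $m_1\Z$ and $m_2\Z$. There are three cases.

If $m_1=m_2=\infty$, then \eqref{R} is our hypothesis.

If $m_1<\infty=m_2$ and $(a,b)\in R$, then $(0,m_1b)\in R$. So $b=0$, and \eqref{R} follows.

If both multiplicities are finite, the corresponding component of the preimage of $U$ in $\Omega$ is the quotient of the bidisc with coordinates $x_i^{1/m_i}$ by the diagonal group $R/(m_1\Z\oplus m_2\Z)$. This group contains no reflection. Since $\Omega$ is smooth, it is trivial.

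Each component of the preimage of $U\setminus D_\infty$ is therefore a product of discs and half-planes. Its coordinates $w_i$ are given by $x_i=w_i^{m_i}$ if $m_i<\infty$, and by $x_i=e^{\sqrt{-1}\,w_i}$ if $m_i=\infty$.

\medskip\noindent
\textbf{Step 2. The metric.}

\noindent
Let $\omega_0$ be a K\"ahler form on $\X$. Let $s_i$ be a section defining $D_i$, and choose a smooth Hermitian metric with $|s_i|<1$. For $N$ large, consider the orbifold version of the Carlson--Griffiths metric \cite{CaG},
$$\omega=N\omega_0+\sum_{m_i<\infty}\sqrt{-1}\,\partial\dbar|s_i|^{2/m_i}-\sum_{m_i=\infty}\sqrt{-1}\,\partial\dbar\log\log|s_i|^{-2}.$$
We use the following standard properties; see \cite{Kob,TY}. In the local computations behind them, a coordinate $w_i$ with $m_i<\infty$ behaves as an ordinary coordinate along $D_\infty$.
\begin{enumerate}
\item[(a)] In the coordinates $w_i$, the metric is uniformly equivalent to the product of the Euclidean metrics on the discs and the Poincar\'e metrics on the half-planes. In particular, $\X\setminus D_\infty$ has finite volume.
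\item[(b)] Its coefficients are uniformly bounded in every $C^k$ norm after the affine changes of coordinates $w_i=a_i+\frac12(\operatorname{Im}a_i)\zeta_i$, $|\zeta_i|<1$, in the half-plane factors.
\item[(c)] It is a good metric in the sense of Mumford \cite{Mum} on the orbifold logarithmic tangent bundle. Consequently, the integrals of $c_1(\omega)^2$ and $c_2(\omega)$ are $(K_{\X}+\Delta)^2$ and $e_{\rm orb}(\X,\Delta)$.
\end{enumerate}
By Step 1, the charts in (b) are embedded in $\Omega$. Hence the pull-back of $\omega$ to $\Omega$ has bounded geometry. Theorem~\ref{t:main} and (c) give $(K_{\X}+\Delta)^2\ge2e_{\rm orb}(\X,\Delta)$.

\medskip\noindent
\textbf{Step 3. The explicit form.}

\noindent
Put $d_i=1-\frac1{m_i}$. Then
$$e_{\rm orb}(\X,\Delta)=e(\X)-\sum_id_i\,e(D_i)+\sum_{i<j}d_id_j\,D_i\cdot D_j ,$$
and $e(D_i)=-K_{\X}\cdot D_i-D_i^2$ by adjunction. Therefore
$$(K_{\X}+\Delta)^2-2e_{\rm orb}(\X,\Delta)=K_{\X}^2-2e(\X)+\sum_i(d_i^2-2d_i)D_i^2=3\tau(\X)-\sum_i\Big(1-\frac1{m_i^2}\Big)D_i^2.\qedhere$$
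\end{proof}

\subsection{Weighted Bergman spaces}
\begin{proof}[Proof of Theorem~\ref{C}]
Take $M=\Omega$, $\Lambda=\Gamma$ and $\omega=\omega_B$. Since $\Omega$ is simply connected, each $J_\gamma$ has a holomorphic logarithm, so Assumption~\ref{ass} holds for every $t$. The positive function $V/K_\Omega$ is $\Gamma$-invariant, hence bounded above and below. Thus $\mathcal H_t=\cA_t(\Omega)$.

(1) For $t\ge\frac12$ we have $\cA_{1-t}(\Omega)\subset\cA_t(\Omega)$. So both spaces vanish, and the claim is Proposition~\ref{p:index}.

(3) The hypothesis gives $\rho\le C'V^{-\theta/2}$. Put $t=\frac{1+\theta}2$. If $f\in\cA_t(\Omega)$, then
$$\int_\Omega|f^2|\,\rho\,V^{1/2}d\lambda\le C'\int_\Omega|f|^2V^{1-t}d\lambda<\infty .$$
Hence $f=0$ by Proposition~\ref{p:L1}. Now apply (1), noting that $t(1-t)=\frac14(1-\theta^2)$. The orbifold canonical bundle is positive, so $c_1^2>0$. For $\theta>0$ we get $c_1^2>8\chi$, that is, $c_1^2>2c_2$.

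(2) The argument just given applies with $\theta=0$, because $\rho$ is bounded. It shows that $\cA_{1/2}(\Omega)=0$, hence that $\cA_t(\Omega)=0$ for all $t\le\frac12$.

By the orbifold form of the Aubin--Yau theorem, $\Omega$ carries a $\Gamma$-invariant K\"ahler--Einstein metric of negative Ricci curvature. As in \cite{Yau}, this gives $c_1^2\le3c_2$, or equivalently $c_1^2\le9\chi$, with equality only if the holomorphic sectional curvature is constant. Suppose that $t\ge\frac23$ and $\cA_t(\Omega)=0$. By (1),
$$\tfrac29\,c_1^2\ \ge\ t(1-t)\,c_1^2\ \ge\ 2\chi\ \ge\ \tfrac29\,c_1^2 .$$
Hence $t=\frac23$ and $c_1^2=3c_2$. Being complete and simply connected with constant negative holomorphic sectional curvature, $\Omega$ is the ball.

Conversely, the vanishing of $\cA_t$ is a biholomorphic invariant of simply connected domains. On the unit ball, $K_\Omega^{1/3}$ is a constant multiple of $(1-|z|^2)^{-1}$. The mean of $|f|^2$ over the sphere of radius $r$ increases with $r$, and $\int^1\frac{dr}{1-r}$ diverges. So $\cA_{2/3}=0$ for the ball.
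\end{proof}

\subsection{Examples of applications}
\begin{enumerate}
\item \textsc{[Small invariants]}

\noindent
A smooth compact quotient by a free action is of general type, so $\chi(\mathcal O_X)\ge1$. The Model Theorem gives $K_X^2\ge8$, with equality for a product of two curves of genus two. Among the minimal surfaces of general type with $p_g=q$, only those with $K^2=8$ or $9$ can be uniformized by a bounded domain.

\medskip
\item \textsc{[Quotients with nodes]}

\noindent
Suppose that $\Gamma$ is cocompact and acts freely in codimension one, and that the singularities of $X$ are $k$ nodes. If $Y$ is the minimal resolution, then $K_X^2=K_Y^2$ and $e_{\rm orb}(X)=e(Y)-\frac32k$. Theorem~\ref{A} becomes the lower bound $k\ge-\tau(Y)$ for the number of nodes.

\medskip
\item \textsc{[The complete quadrangle]}

\noindent
Let $\X$ be the quintic del Pezzo surface, and give each of its ten lines the multiplicity $m\ge3$. Then $K_{\X}+\Delta=-(1-\frac2m)K_{\X}$ is ample. Here $\tau(\X)=-3$ and $D_i^2=-1$, so the inequality of Theorem~\ref{B} reads $m^2\ge10$. The orbifold with $m=3$ is thus not a quotient of a bounded domain. The orbifold with $m=5$ is a ball quotient \cite{Hir83}, and for $m=\infty$ we obtain $\mathcal M_{0,5}$, which is uniformized by a Bers domain.

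\medskip
\item \textsc{[The monodromy at infinity]}

\noindent
Let $\X$ be a product of two curves of genus at least two, and let $D$ be a smooth ample curve. Then $\X\setminus D$ is a quotient of a domain contained in the bidisc, and the meridian of $D$ acts trivially on this domain. With the multiplicity $\infty$, the inequality of Theorem~\ref{B} would read $0\ge D^2$, which is false. A hypothesis on the meridians is therefore needed in that theorem.
\end{enumerate}

\end{document}
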